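\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\CC}{\mathbb C}
\newcommand{\sT}{\mathsf T}
\newcommand{\sK}{\mathsf K}
\newcommand{\sG}{\mathsf G}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\Res}{Res}

\title{Loop equations and universality for colored maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the critical behavior of the Ising model on random quadrangulations is unchanged by an arbitrary weak interaction of finite range that respects spin reversal. In every genus, the asymptotics of the partition function is given by the topological recursion on the $(3,4)$ curve at the critical temperature, and on the $(2,3)$ curve away from it. The transition is of third order, and the magnetization has the Boulatov--Kazakov exponents. No solvability of the perturbed model is assumed. We show instead that the loop equations reduce any local perturbation of a two-matrix model to an evolution equation in finitely many couplings, whose Hamiltonian is analytic across the critical points.
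\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the enumeration of \emph{colored maps}, that is, surfaces glued from colored polygons and weighted by a local rule. The basic example is the Ising model, where there are two colors and only adjacent faces interact. It is equivalent to the enumeration of bi-colored maps, or of dessins d'enfants, and it is described by the two-matrix model. Kazakov and Boulatov solved it in genus zero \cite{Ka,BK}, and the topological recursion solves it in all genera \cite{EO05,CEO,EO07}.

Dunin-Barkowski, Orantin, Popolitov and Shadrin \cite{DOPS} derived the loop equations behind this solution by removing an edge from a map. They observed that the derivation applies to any formal matrix model. The next step, from the loop equations to a spectral curve, is much more fragile. It works for their 4-colored maps because these happen to be described by a chain of matrices, and they point out that this coincidence is lost for six colors. The list of solvable models has grown since, see for example \cite{BCCG} and, for methods of closing the loop equations, \cite{Ku}. But a general local rule is not on this list.

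One expects nevertheless that the solvable models describe all the others, in the sense that the asymptotics of large maps should not depend on the details of the rule. This \emph{universality} is the reason why maps are used as a model of two-dimensional gravity \cite{KPZ}. For the Ising model it predicts that the partition function of maps of genus $g$ with $n$ faces grows as $\mu^n n^{5(g-1)/2-1}$, except at one temperature, where it grows as $\mu^n n^{7(g-1)/3-1}$.

The rigorous results at the critical temperature that we know of, such as \cite{BBM,AMS}, all concern exactly solved models. General multi-matrix models are understood for small weights of the faces \cite{GMS,FG}, but this does not reach the singularity that governs large maps. Borot's theory of stuffed maps \cite{Bo} gives a recursion in the genus for general multi-trace potentials in one matrix. The closest result to ours is due to Malyshev \cite{Ma}, who obtained by a cluster expansion the asymptotics for planar triangulations with general spins at high temperature. On the fixed square lattice, universality of the critical Ising model under weak finite-range interactions is known through the renormalization group, see \cite{GGM}.

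We prove universality for random maps, at the critical temperature and on both sides of it, in all genera (Theorem~\ref{thm:main}). The interaction may involve any bounded number of spins and the local geometry of the map. It only has to be weak and invariant under reversal of the spins. We obtain not only the exponents but also the constants: after one normalization common to all genera, they are given by the topological recursion on a Chebyshev curve.

The proof returns to the loop equations. For a perturbed model they do not close. They do, however, express the expectation of every trace through finitely many traces $\Tr A^j$, and we show that these expressions converge on a domain that can be made as large as we wish. So the partition function satisfies a Schr\"odinger equation in finitely many couplings, with the strength of the perturbation as time (Theorem~\ref{thm:evolution}). Its Hamiltonian is regular at the critical points. All singularities therefore come from the initial condition, which is computed by the topological recursion, and they are carried along the characteristics.

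Several ingredients have predecessors. Higuchi, Itoi, Nishigaki and Sakai \cite{HINS} used loop equations to eliminate the interactions generated by a renormalization step in one- and two-matrix models. That a small double-trace term does not change the exponent of pure gravity was seen in \cite{DDSW}. The cells of Section~\ref{sec:cells} combine the usual polymer expansion with the formalism of \cite{Bo}, and Lemma~\ref{lem:scaling} is a version of the theorem on singular limits in \cite[Section~8]{EO07}.

\subsection{Organization of the paper}
In Section~\ref{sec:maps} we define the models and state the main theorem.

In Section~\ref{sec:matrix} we recall the solution of the two-matrix model and write our models as its perturbations.

In Section~\ref{sec:loop} we derive the evolution equation and study its characteristics.

In Section~\ref{sec:curve} we construct a family of spectral curves for the perturbed model and find its singular member.

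In Section~\ref{sec:critical} we apply the topological recursion to this family and finish the proof.

In Section~\ref{sec:high} we treat maps with any number of colors at high temperature.

\section{Colored maps with local interactions}\label{sec:maps}

\subsection{Definitions}
Fix an integer $q\geq1$. A \emph{colored square} is an oriented square with a spin in $\{+1,-1\}$ and a label in $\{1,\dots,q\}$. The case $q=1$ already contains the Ising model.

\begin{definition}
A \emph{pattern} is a finite connected collection of colored squares, some of whose sides are glued in pairs compatibly with the orientations. It is a \emph{colored quadrangulation} if all sides are glued. An \emph{occurrence} of a pattern $P$ in a pattern $M$ is an orientation-preserving identification of the squares of $P$ with distinct squares of $M$, which preserves the colors and sends each glued pair of sides to a glued pair. We denote the number of occurrences by $N_P(M)$.
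\end{definition}

Fix a finite set $\mathcal P$ of patterns, closed under reversal of all spins. An \emph{interaction} is a real vector $J=(J_P)_{P\in\mathcal P}$. It is \emph{even} if it is invariant under this reversal.

\begin{definition}
The partition function in genus $g$ is
\begin{equation}\label{eq:Q}
Q_{g,n}=\sum_M\frac{q^{-n}\,c^{\,e_{+-}(M)}}{|\Aut M|}\exp\Big(hS(M)+\sum_{P\in\mathcal P}J_PN_P(M)\Big).
\end{equation}
Here $M$ runs over the colored quadrangulations of genus $g$ with $n$ faces, $e_{+-}(M)$ is the number of edges that separate opposite spins, and $S(M)$ is the sum of the spins. The magnetic field $h$ is zero unless we differentiate with respect to it.
\end{definition}

\begin{example}
For $J=0$ this is the Ising model at inverse temperature $-\frac12\log c$. Any sum, over the faces of $M$, of a function of the colored ball of radius $r$ around the face in the dual graph has the form $\sum J_PN_P(M)$. This follows by M\"obius inversion on the finite set of rooted patterns of radius at most $r$, ordered by occurrence. Thus \eqref{eq:Q} includes next-nearest-neighbor and multi-spin couplings, weights for vertices of a given degree, and incidence matrices on $2q$ colors.
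\end{example}

\subsection{Asymptotics}
To name the limiting constants we recall the topological recursion \cite{EO07}. Let $x$ and $Y$ be Laurent polynomials. We call the curve \emph{regular} if the zeros of $dx$ are simple and are not zeros of $dY$. Put $\om_{0,1}=Ydx$ and $\om_{0,2}=dz_1dz_2/(z_1-z_2)^2$. A pair $(g,n)$ is \emph{stable} if $n\geq1$ and $2g-2+n>0$. For such a pair, with $I=\{2,\dots,n\}$,
\begin{multline}\label{eq:TR}
\om_{g,n}(z_1,z_I)=\sum_{dx(a)=0}\Res_{z=a}
\frac{\frac12\int_{\iota z}^z\om_{0,2}(\cdot,z_1)}{\om_{0,1}(z)-\om_{0,1}(\iota z)}
\Big(\om_{g-1,n+1}(z,\iota z,z_I)\\
+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\om_{g_1,1+|I_1|}(z,z_{I_1})\,\om_{g_2,1+|I_2|}(\iota z,z_{I_2})\Big).
\end{multline}
Here $\iota$ is the local involution preserving $x$, and terms containing $\om_{0,1}$ are omitted from the last sum. The stable $\om_{g,n}$ are symmetric and have poles only at the zeros of $dx$, with polar parts anti-invariant under $\iota$. We write $[f_1,\dots,f_n]_g$ for the sum of the residues of $f_1(z_1)\cdots f_n(z_n)\om_{g,n}$ at these zeros, in all variables. For instance,
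\begin{equation}\label{eq:03}
[f_1,f_2,f_3]_0=-\sum_{dx(a)=0}\frac{f_1'f_2'f_3'}{x''Y'}(a).
\end{equation}

Consider the Chebyshev polynomials
\[
\chi_2=\xi^2-2,\qquad\chi_3=\xi^3-3\xi,\qquad\chi_4=\xi^4-4\xi^2+2 .
\]
For $p=2,3$, the \emph{$(p,p+1)$ curve} is $x=\chi_p$, $Y=\chi_{p+1}$. We mark its brackets with a superscript and put
\[
\alpha_p=2+\frac1p,\qquad
\kappa_g^{(p)}=\frac{(p+1)^3\,[\xi,\xi,\xi]^{(p)}_g}{\Gamma(3+\alpha_p(g-1))}.
\]
These numbers are positive, see Lemma~\ref{lem:positive}. The following is our main result.

\begin{theorem}\label{thm:main}
Let $\mathcal I\subset(0,1)$ be a compact interval with $1/4$ in its interior. There is $\e_0>0$ such that every even interaction with $\max|J_P|\leq\e_0$ has a critical value $c_*\in\mathcal I$ with the properties below. This value is real analytic in $J$ and equals $1/4$ for $J=0$.
\begin{enumerate}
\item For every $c\in\mathcal I$ there are $\mu,\lambda>0$ such that for all $g\geq0$, as $n\to\infty$,
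\begin{equation}\label{eq:main}
Q_{g,n}\sim\nu\,\kappa^{(p)}_g\,\lambda^{g-1}\,\mu^n\,n^{\alpha_p(g-1)-1},
\qquad
(p,\nu)=\begin{cases}(2,4),&c<c_*,\\(3,2),&c=c_*,\\(2,2),&c>c_*.\end{cases}
\end{equation}
\item The free energy $\log\mu$ is real analytic in $c\neq c_*$ and of class $C^2$ on $\mathcal I$. Its third derivative has a non-zero jump at $c_*$.
\item Let $\mathbb E_n$ be the expectation for the weights \eqref{eq:Q} in genus zero. Then
\[
\mathbb E_nS^2\sim\mathcal M(c)^2n^2\ \ (c<c_*),\qquad
\mathbb E_nS^2\sim C_1n^{5/3}\ \ (c=c_*),
\]
and $\mathbb E_nS^2=O(n)$ for $c>c_*$. The spontaneous magnetization $\mathcal M(c)$ is positive, and $\mathcal M(c)\sim C_2(c_*-c)^{1/2}$ as $c\uparrow c_*$. Here $C_1,C_2>0$.
\end{enumerate}
\end{theorem}

\section{Maps and matrix models}\label{sec:matrix}

\subsection{Perturbations of the two-matrix model}
Let
\[
U=V(A)+W(B)-cAB,\qquad c\neq0,
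\]
where $V,W$ are polynomials without constant and linear terms, and the quadratic part of $U$ is non-degenerate. We assume that $d=\deg V'\geq d'=\deg W'\geq1$ and $dd'>1$.

For a word $w$ in the $N\times N$ matrices $A,B$ put $\sigma(w)=\frac TN\Tr w$, and let $\hbar=(T/N)^2$. We regard $\hbar$, $T=\sigma(1)$ and the $\sigma(w)$, for non-empty cyclic words $w$, as the free generators of a polynomial ring $\mathcal R$. The \emph{size} of a monomial in $T$ and the $\sigma(w)$ is its number of factors plus its number of letters.

\begin{definition}\label{def:local}
A \emph{local perturbation} is a series $\Psi=\sum_{k\geq1}\sum_g\e^k\hbar^g\Psi_{k,g}\in\mathcal R[[\e]]$ for which there are constants $C,C_g$ such that the monomials of $\Psi_{k,g}$ have size at most $Ck$, and the absolute values of its coefficients add up to at most $C_gC^k$.
\end{definition}

For example, $\e\sigma(P)$ is local for any non-commutative polynomial $P$. Choose $D\geq dd'-1$ and introduce couplings $t=(t_j,\tilde t_j)_{1\leq j\leq D}$. We put
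\[
\Theta=\sum_{j=1}^D\big(t_j\sigma(A^j)+\tilde t_j\sigma(B^j)\big)+\Psi,
\]
\[
Z=\int^{\mathrm{formal}}e^{(\Theta-\sigma(U))/\hbar}\,dA\,dB=\exp\sum_{g\geq0}\hbar^{g-1}F_g .
\]
The integral is defined by Wick's rule for the quadratic part of $U$, and is normalized by the Gaussian integral. Thus $F_g\in\CC[[T,t,\e]]$ counts connected gluings of genus $g$, with weight $T$ per vertex.

We shall use the fact that the number of maps of genus $g$ with $E$ edges is at most $C_g13^E$ \cite{BC}. At $\e=0$ it implies that all $F_g$ converge on one polydisc around $T=t=0$, independent of $g$. Indeed, a map with $v$ vertices and $k$ faces weighted by $t$ has $E\leq3(v+k+2g)$, since its other faces have at least three sides.

\subsection{Spectral curve and topological recursion}
In this subsection $\e=0$. Put $V_t(x)=V(x)-\sum t_jx^j$ and $W_t(y)=W(y)-\sum\tilde t_jy^j$. We write $\oint$ for $1/2\pi i$ times the integral over a large circle.

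\begin{theorem}[{\cite{EO05,CEO}, see also \cite[Chapter~8]{Ey} and \cite{DOPS}}]\label{thm:known}
For small $T$ and $t$, let $x(z)\in\gamma z+\CC[z^{-1}]$ and $y(z)\in\gamma z^{-1}+\CC[z]$ be the solution of
\begin{equation}\label{eq:curve}
\begin{aligned}
cy&=V_t'(x)-T/x+O(z^{-2}),&&z\to\infty,\\
cx&=W_t'(y)-T/y+O(z^2),&&z\to0,
\end{aligned}
\end{equation}
whose coefficients tend to zero with $(T,t)$. Let $\om_{0,1}=-cy\,dx$. Then $\p F_0/\p t_j=\oint x^j\om_{0,1}$. If the curve is regular, then $\p F_g/\p t_j=\oint x^j\om_{g,1}$ for all $g$.
\end{theorem}

Let $v=(\delta t_j,\delta\tilde t_j,\delta T)$ be a variation of the parameters. Comparing the poles at $0$ and $\infty$ by means of \eqref{eq:curve}, we get
\begin{equation}\label{eq:Lambda}
\begin{gathered}
-c(\delta y\,dx-\delta x\,dy)=d\Lambda_v,\\
\Lambda_v=\sum_j\delta t_j\,(x^j)_+-\sum_j\delta\tilde t_j\,(y^j)_-+\delta T\log z .
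\end{gathered}
\end{equation}
The subscripts select the positive and the negative powers of $z$. So the variation of $\p F_0/\p t_j$ is $\oint x^jd\Lambda_v$, and symmetrically for $\tilde t_j$. In particular:
\begin{equation}\label{eq:poly}
\parbox{0.82\textwidth}{\emph{the moments $m=\p F_0/\p t$ and their first derivatives in $t$ and $T$ are polynomials in the coefficients of $x$ and $y$.}}
\end{equation}
For example, $\p^2F_0/\p t_1\p\tilde t_1=\gamma^2$. We denote the tensor of $n$-th derivatives of $F_g$ by $F_g^{(n)}$.

\begin{lemma}\label{lem:jets}
Let $(g,n)$ be stable. Let $v_1,\dots,v_n$ be variations of $V_t,W_t$ at fixed $T$ that do not raise their degrees, and suppose that $v_1$ changes only $V_t$. On a regular curve,
\[
F_g^{(n)}(v_1,\dots,v_n)-[\Lambda_{v_1},\dots,\Lambda_{v_n}]_g
\]
is a finite sum of a function $f_0$ and of brackets $[f_1,\dots,f_k]_g$ of Laurent polynomials, with $k<n$. Here $f_0$ and the coefficients of the $f_i$ are polynomials in the coefficients of $x,y$ and the inverses of the two extreme coefficients of $x$.
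\end{lemma}

\begin{proof}
A bracket can be computed by applying $-(\Res_0+\Res_\infty)f_i$ in each variable. The same pairing of $\Lambda_v$ with $\om_{0,2}$ gives $d\Lambda_v$, the variation of $\om_{0,1}$ at fixed $x$. By the variational formula \cite[Theorem~5.1]{EO07}, the variation of any $\om_{g,k}$ at fixed $x$ is then the pairing of $\Lambda_v$ with $\om_{g,k+1}$.

When we differentiate a bracket, we therefore either append $\Lambda_v$, or replace one $f_i$ by $\delta f_i-f_i'\,\delta x/x'$. The latter may be replaced by the sum of its polar parts at $0$ and $\infty$, which is a Laurent polynomial of the stated kind. For $g\geq1$ we start from $\p F_g/\p t_j=[(x^j)_+]_g$. For $g=0$ we start from $\oint x^jd\Lambda_{v_2}$, with $d\Lambda_{v_2}$ written as a pairing with $\om_{0,2}$. The terms in which $\om_{0,2}$ is never differentiated make up $f_0$.
\end{proof}

\subsection{A matrix model for local interactions}\label{sec:cells}

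\begin{lemma}\label{lem:cells}
Let $J_P=\e j_P$ and
\begin{equation}\label{eq:U}
U=\tfrac12(A^2+B^2)-cAB-\tfrac14\big(e^hA^4+e^{-h}B^4\big).
\end{equation}
There is a local perturbation $\Psi^{\mathrm{int}}$ such that
\[
F_g|_{t=0}=\sum_nQ_{g,n}\,(1-c^2)^{-2n}\,T^{n+2-2g}.
\]
It is holomorphic in $(c,h,j)$ for $c^2\neq1$, with locally uniform constants in Definition~\ref{def:local}. It is invariant under $(A,B)\mapsto(-A,-B)$ and, if $j$ is even, under $(A,B,h)\mapsto(B,A,-h)$.
\end{lemma}

\begin{proof}
Expand $\exp\sum J_PN_P(M)$ as a sum over sets $O$ of occurrences, each occurrence of $P$ having weight $e^{\e j_P}-1$. Cut $M$ along all edges that are not the image of a glued pair under an element of $O$. The pieces are patterns, which we call \emph{cells}. Each cell $K$ carries a set of occurrences that \emph{covers} it, meaning that every glued pair of $K$ is such an image. Conversely, any connected gluing of cells with covering sets, along all their free sides, gives a unique pair $(M,O)$.

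A cell with $|K|$ squares and $e(K)$ glued pairs thus receives the weight
\[
w_\e(K)=\frac{q^{-|K|}e^{hS(K)}c^{\,e_{+-}(K)}}{(1-c^2)^{e(K)}}\sum_{O\text{ covers }K}\ \prod_{o\in O}\big(e^{\e j_{P(o)}}-1\big).
\]
Write $A$ or $B$ on each free side, according to the spin of its square. Let $w_1,\dots,w_b$ be the cyclic words read on the boundary components, together with one empty word for each interior vertex. Then $|K|-e(K)+b=2-2g(K)$. We set
\[
\Psi^{\mathrm{int}}=\sum_K\hbar^{g(K)}\,\frac{w_\e(K)-w_0(K)}{|\Aut K|}\,\sigma(w_1)\cdots\sigma(w_b).
\]
The subtracted terms are single unglued squares, and they form the quartic part of $-\sigma(U)$. In units of $T/N$, the propagators of \eqref{eq:U} are $1/(1-c^2)$ for equal spins and $c/(1-c^2)$ for opposite ones. So Wick's rule glues the cells with the required weights.

A cell that contributes to $\e^k$ is covered by at most $k$ occurrences, so $|K|\leq Ck$. There are at most $C_gC^k$ such cells of genus $g$. Each contains $O(k)$ occurrences, so $|w_\e(K)|\leq C^k$ for $|\e|=1$, and Cauchy's inequality gives the bound on the coefficients. The first symmetry holds because every cell has an even number of free sides. The second is the reversal of spins.
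\end{proof}

\section{Loop equations and an evolution equation}\label{sec:loop}

In this section $U$ is any potential as in Section~\ref{sec:matrix}, and $\Psi$ is any local perturbation.

\begin{theorem}\label{thm:evolution}
There is a power series $H=\sum_g\hbar^gH_g$ in $(\e,t)$, whose coefficients are polynomials in $\hbar$, $T$ and $m_1,\dots,m_{dd'-1}$, such that
\begin{equation}\label{eq:Schr}
\hbar\frac{\p Z}{\p\e}=H\Big|_{m_j=\hbar\,\p/\p t_j}\,Z ,
\end{equation}
with all derivatives placed on the right. For every $L$ there is $\eta>0$ such that all $H_g$ converge absolutely for
\[
|T|,|m_j|\leq L,\qquad|\e|,|t_j|,|\tilde t_j|\leq\eta .
\]
If $U$ and $\Psi$ depend holomorphically on parameters, with fixed $d,d'$ and locally uniform constants, then so does $H$, with $\eta$ locally uniform. Real data give a real $H$.
\end{theorem}

The point is that $L$ is arbitrary. It may be much larger than the radius of convergence of the $F_g$.

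\subsection{Loop equations}
Let $f=(f_A,f_B)$ be a pair of non-commutative polynomials. Let $\delta_f$ be the derivation of $\mathcal R$ that replaces one letter $A$ by $f_A$, or one letter $B$ by $f_B$, in all possible ways. If $f_A,f_B$ are words, put
\[
\dv f=\sum_{f_A=w_1Aw_2}\sigma(w_1)\sigma(w_2)+\sum_{f_B=w_1Bw_2}\sigma(w_1)\sigma(w_2),
\]
and extend this linearly. Write $\langle\Phi\rangle$ for the integral $Z$ with $\Phi\in\mathcal R[[\e,t]]$ inserted. The loop equations are
\begin{equation}\label{eq:loop}
\big\langle\Phi\,\delta_f\sigma(U)\big\rangle=\big\langle\Phi\,(\dv f+\delta_f\Theta)+\hbar\,\delta_f\Phi\big\rangle .
\end{equation}
This is Gaussian integration by parts. In terms of maps it is the removal of an edge, as in \cite[Section~4]{DOPS}: the term $\dv f$ cuts a boundary in two, and $\delta_f\Phi$ joins two boundaries.

Give the letters the degrees $\deg A=1$ and $\deg B=d+1$, and let $|w|$ be the number of letters of $w$. Call the words $A^j$ with $0\leq j<dd'$ \emph{basic}.

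\begin{lemma}\label{lem:rewrite}
For every non-basic cyclic word $w$ there are a pair $f$ and a polynomial $r$ with
\[
\sigma(w)=\delta_f\sigma(U)+\sigma(r).
\]
All words in $f$ and $r$ have degree at most $\deg w-1$. The number of these words, their coefficients, and the differences between their lengths and $|w|$ are bounded independently of $w$.
\end{lemma}

\begin{proof}
Put $E_A=V'(A)-cB$ and $E_B=W'(B)-cA$, so that $\delta_f\sigma(U)=\sigma(f_AE_A+f_BE_B)$. Let $\tilde B=V'(A)/c=B+E_A/c$. If $w=w'B$ cyclically, take $f=(-w'/c,0)$ and $r=w'\tilde B$.

Otherwise $w=A^n$ with $n\geq dd'$. Write $W'(y)=\sum b_ky^k$. Then
\[
W'(\tilde B)-cA=E_B+\frac1c\sum_{i,j\geq0}b_{i+j+1}\tilde B^iE_AB^j .
\]
The left-hand side is a polynomial in $A$ of degree $dd'$. Multiply the identity by $A^{n-dd'}$, divide by the leading coefficient and apply $\sigma$. This gives the required relation, with $\deg r\leq n-1$, $\deg f_B=n-dd'$, and
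\[
\deg f_A\leq n-dd'+(d'-1)(d+1)\leq n-1 .\qedhere
\]
\end{proof}

\subsection{Elimination of the non-basic traces}

\begin{proof}[Proof of Theorem~\ref{thm:evolution}]
Call a monomial basic if all its factors are. Let $\pi$ be the projection onto the span of the basic monomials. In every other monomial choose a non-basic factor $\sigma(w)$, take $f,r$ from Lemma~\ref{lem:rewrite}, and put
\[
\sK\big(\sigma(w)\Phi\big)=\big(\sigma(r)+\dv f+\delta_f\Theta\big)\Phi+\hbar\,\delta_f\Phi .
\]
Let $\sK$ vanish on basic monomials, and extend it linearly over $\CC[\hbar][[\e,t]]$. By \eqref{eq:loop}, $\langle\Phi\rangle=\langle\pi\Phi\rangle+\langle\sK\Phi\rangle$ for all $\Phi$. At $\e=t=0$ the operator $\sK$ lowers the total degree of the words, so $\sK^n\Phi\to0$ in the $(\e,t)$-adic topology. Since $\hbar\,\p_\e Z=\langle\p_\e\Psi\rangle$, equation \eqref{eq:Schr} holds with
\[
H=\pi\sum_{n\geq0}\sK^n\,\p_\e\Psi,\qquad m_j=\sigma(A^j).
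\]

We turn to the convergence, and assume $L\geq1$. For $R\geq4$ put
\[
\|\sigma(w)\|=\frac{L\,R^{\deg w}}{(1+|w|)^2},\qquad\|\e\|=\|t_j\|=\|\tilde t_j\|=\eta .
\]
This includes $\|T\|=L$. Extend the norm multiplicatively to monomials. Let $\mathcal A_R$ be the Banach algebra of series without $\hbar$ that have a finite weighted $\ell^1$ norm. Define $\|f\|$ in the same way, giving each word $w$ the weight $\|\sigma(w)\|$.

For the data of Lemma~\ref{lem:rewrite}, and for a monomial $\Phi$ with $\ell$ letters, we have
\begin{gather}
\|\sigma(r)\|+\|f\|\leq CR^{-1}\|\sigma(w)\|,\label{eq:n1}\\
\|\dv f\|\leq14L\|f\|,\label{eq:n2}\\
\|\delta_f\Phi\|\leq(1+\ell)^3\|f\|\,\|\Phi\|.\label{eq:n3}
\end{gather}
Here $C$ depends only on $U$, and \eqref{eq:n1} restates the lemma. Inequality \eqref{eq:n2} follows from
\[
\sum_{i+j=n-1}(1+i)^{-2}(1+j)^{-2}\leq14(1+n)^{-2}.
\]
For \eqref{eq:n3}, a substitution in a factor $\sigma(v)$ can be made in $|v|$ places, and each result has norm at most $R^{\deg v}\|f\|\leq(1+|v|)^2\|\sigma(v)\|\,\|f\|$.

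First choose $R_0\geq4$ with $C(1+14L)/R_0\leq1/4$. Then choose $\eta$ as follows. Take $R=2R_0$, and give each monomial with $\ell$ letters the additional weight $(1+\ell)^3$. By Definition~\ref{def:local}, for small $\eta$ the coefficient of every power of $\hbar$ in $\Theta$ and in $\p_\e\Psi$ has a finite norm, and the norm of $\Theta|_{\hbar=0}$ is at most $1$.

Write $\sK=\sum\hbar^g\sK_g$. The three inequalities show that $\|\sK_0\|\leq1/2$ on $\mathcal A_R$ for every $R\in[R_0,2R_0]$. They also show that each $\sK_g$ is bounded from $\mathcal A_R$ to $\mathcal A_{R'}$ whenever $R_0\leq R'<R\leq2R_0$, because $(1+\ell)^3(R'/R)^\ell$ is bounded. The coefficient of $\hbar^g$ in $\sum\sK^n$ is a finite sum of products
\[
(1-\sK_0)^{-1}\sK_{g_1}(1-\sK_0)^{-1}\cdots\sK_{g_k}(1-\sK_0)^{-1},\qquad g_i\geq1 .
\]
Lowering $R$ in $k$ steps, we see that it maps $\mathcal A_{2R_0}$ to $\mathcal A_{R_0}$. So $H_g\in\mathcal A_{R_0}$ for all $g$. This proves the convergence, since $\|\sigma(A^j)\|\geq L$. All estimates are locally uniform in the parameters.
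\end{proof}

\subsection{Characteristics}\label{sec:char}
We now allow $H$ to depend also on variables $\tilde m_j$ standing for $\hbar\,\p/\p\tilde t_j$, and we write $m$ for all these variables together. Dividing \eqref{eq:Schr} by $Z$ and using Taylor's formula, we obtain
\begin{equation}\label{eq:connected}
\sum_g\hbar^g\p_\e F_g=\exp\Big(\sum_{\substack{g\geq0,\ a\geq1\\(g,a)\neq(0,1)}}\frac{\hbar^{g+a-1}}{a!}F_g^{(a)}(\p_m,\dots,\p_m)\Big)H\,\bigg|_{m=\p_tF_0}.
\end{equation}
In genus zero this is the Hamilton--Jacobi equation $\p_\e F_0=H_0$. Its characteristics are given by
\begin{equation}\label{eq:flow}
\frac{dt}{d\e}=-\p_mH_0,\qquad\frac{dm}{d\e}=\p_tH_0 .
\end{equation}
For $g\geq1$, the derivative of $F_g$ along a characteristic is expressed through lower genera. Hence \eqref{eq:connected} has a holomorphic solution, with the given values at $\e=0$, on a polydisc in $(T,t,\e)$ that is independent of $g$. The equation determines the expansion in $\e$ uniquely, so this solution is the sum of our formal series.

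Let $\theta$ collect the couplings conjugate to $m$, the weight $T$, and any other parameters in which we want to differentiate. Let $\sG_\e=\p\theta(\e)/\p\theta(0)$ be the Jacobian matrix of the characteristics that start with $m=\p_tF_0$. The matrices $\sG_\e$ and $\p m(\e)/\p\theta(0)$ are determined by the differential of the flow \eqref{eq:flow} and the initial value of $\p m/\p\theta$. Suppose that this initial value is bounded and the initial points lie in a compact subset of the domain of $H$. Then $\sG_\e=1+O(\e)$, and for small $\e$ the second derivatives
\[
\p_\theta\p_tF_0=\frac{\p m(\e)}{\p\theta(0)}\,\sG_\e^{-1}
\]
stay bounded. No bound on third derivatives is needed for this.

\begin{lemma}\label{lem:transport}
Along a characteristic, the stable tensors $F_g^{(n)}$ solve a triangular system of inhomogeneous linear differential equations. So they continue analytically along a holomorphic family of characteristics as above, whenever their initial values do.

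Moreover, let $\delta\to0$ be a positive parameter on such a family, and let $2<\alpha<3$. Suppose that $F_g^{(n)}=O(\delta^{\alpha(1-g)-n})$ at $\e=0$ for all stable $(g,n)$. Then, for bounded vectors $v_i$,
\[
F_g^{(n)}\big|_\e(\sG_\e v_1,\dots,\sG_\e v_n)=F_g^{(n)}\big|_0(v_1,\dots,v_n)+o\big(\delta^{\alpha(1-g)-n}\big).
\]
For $(g,n)=(0,3)$ the error is $O(1)$.
\end{lemma}

\begin{proof}
Differentiate the coefficient of $\hbar^g$ in \eqref{eq:connected} $n$ times in $\theta$. A term on the right is a derivative of some $H_{g_0}$, which has received $e_0$ of the $n$ derivatives directly, times factors $F_{g_i}^{(a_i+e_i)}$. In the $i$-th factor, $a_i\geq1$ indices are contracted with $m$-derivatives of $H_{g_0}$, and $e_i$ indices are external. No factor is $F_0^{(1)}$, and
\[
g_0+\sum_i(g_i+a_i-1)=g,\qquad e_0+\sum_ie_i=n .
\]

The term with $F_g^{(n+1)}$ combines with $\p_\e F_g^{(n)}$ into the derivative along the characteristic. In the terms with $F_g^{(n)}$, the one remaining external derivative falls on $\p_mH_0$, directly or through a factor $F_0^{(2)}$. These terms complete the Lie derivative of $F_g^{(n)}$ along the vector field $-\p_mH_0$. So the $\e$-derivative of the pull-back of $F_g^{(n)}$ by $\sG_\e$ is the sum of the remaining terms. These contain only $F_0^{(2)}$ and stable tensors that precede $(g,n)$ in the lexicographic order. This proves the first claim.

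We prove the estimate by induction in the same order. A term without stable factors is bounded. This is enough because $\alpha(1-g)-n<0$, and for $(0,3)$ there are no other terms. In general, let $k_1$ and $k_2$ count the factors $F_0^{(2)}$ with $a_i=1$ and $a_i=2$. By the induction hypothesis the term is $O(\delta^{-\alpha g-n+E})$, where
\[
E=(\alpha-1)\sum_{i\text{ stable}}a_i+\alpha(g_0+k_2)+(e_0+k_1).
\]
Suppose that there is a stable factor. Since $\alpha>2$, we have $E>\alpha$ unless the sum of the stable $a_i$ is $1$, $g_0=k_2=0$ and $e_0+k_1\leq1$. These exceptions are exactly the terms that we have already absorbed. It remains to integrate in $\e$.
\end{proof}

\section{Spectral curves for the perturbed model}\label{sec:curve}

We return to the potential \eqref{eq:U}, for which $dd'=9$. By compactness it is enough to work with $c$ in a small neighborhood of a given $c_0\in(0,1)$, and with all sufficiently small $\e_0>0$. Write $J=\e_0j$ with $|j_P|\leq1$. We take $D=10$ and
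\[
\Psi=\Psi^{\mathrm{int}}-\e\,\sigma(A^{10}+B^{10}),\qquad t_9=\tilde t_9=0,\qquad t_{10}=\tilde t_{10}=\e_0 .
\]
Our model is the point $\e=\e_0$, $t_j=\tilde t_j=0$ for $j\leq8$. The terms of degree ten cancel there. Their purpose is to keep the degrees of the potentials constant at $\e=0$, as Lemma~\ref{lem:jets} requires.

The function $Z$ is invariant under the two symmetries of Lemma~\ref{lem:cells}, acting also on $t$. Equation \eqref{eq:Schr} is linear in $H$, so we may average $H$ over these symmetries. Then $H$ depends on $m_j,\tilde m_j$ for $j\leq8$, and the flow \eqref{eq:flow} is equivariant. We put $\theta=(t_j,\tilde t_j,T,h)_{j\leq8}$.

\subsection{Symmetric curves}
Let $h=0$ and $t_j=\tilde t_j$, with $t_j=0$ for odd $j$. Then
\[
x(z)=\gamma\big(z+a_1z^{-1}+a_3z^{-3}+\dots+a_9z^{-9}\big),\qquad y(z)=x(1/z).
\]
Put $\gamma^2=c\rho/3$. Conditions \eqref{eq:curve} say that $c\gamma a_k$ is the coefficient of $z^k$ in $V_t'(x)$, and that $c\gamma+T/\gamma$ is the coefficient of $z^{-1}$. When all $t_j$ vanish, including $t_{10}$, they give
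\[
a_1=\frac1{c(1+\rho)},\qquad a_3=-\frac\rho3,\qquad a_5=a_7=a_9=0,
\]
and $T=\sT_0(\rho)$, where, as in \cite{BK},
\begin{equation}\label{eq:T0}
\sT_0=\frac13\Big(\frac\rho{(1+\rho)^2}-c^2\rho+\frac{c^2\rho^3}3\Big),\qquad
\sT_0'=\frac{(1-\rho)\big(1-c^2(1+\rho)^4\big)}{3(1+\rho)^3}.
\end{equation}
After division by $\gamma$, the equations for the $a_k$ are polynomial in $(\rho,a_k,t)$. Their Jacobian matrix at $t=0$ is $\operatorname{diag}(c(1+\rho),c,c,c,c)$. So the $a_k$ and $T$ are holomorphic in $(\rho,t)$ for $\rho$ in any compact subset of $\CC\setminus\{-1\}$ and small $t$. By \eqref{eq:poly} and parity, so are $m$ and $\p m/\p\theta$.

Let $\rho_c^0=\min(1,c^{-1/2}-1)$ and $T_c^0=\sT_0(\rho_c^0)$. The inverse series $\rho_0(T)$ of $\sT_0$ has non-negative coefficients, because $\gamma^2=\p^2F_0/\p t_1\p\tilde t_1$ counts maps. Its coefficients of $T$ and $T^2$ are positive. By Pringsheim's theorem its radius of convergence is $T_c^0$, and
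\begin{equation}\label{eq:inside}
|\rho_0(T)|<\rho_c^0\qquad\text{for }|T|\leq T_c^0,\ T\neq T_c^0 .
\end{equation}
The derivative $\sT_0'$ has no zeros in $|\rho|<\rho_c^0$. From now on $\rho$ ranges over a connected neighborhood of $\rho_0(\{|T|\leq T_c^0\})$, taken for $c=c_0$, with compact closure in $\CC\setminus\{-1\}$. We choose $L$ in Theorem~\ref{thm:evolution} so that $|T|,|m_j|<L/2$ there.

\subsection{The singular member of the family}
We ask that the characteristic starting from the curve $(\rho,t)$ arrive at our model at time $\e_0$. The flow is $O(\e_0)$-close to the identity. So the implicit function theorem gives a unique holomorphic solution $t(\rho)=O(\e_0)$. We obtain a family of curves with parameter $\rho$, on which
\[
T=\sT(\rho)=\sT_0(\rho)+O(\e_0),\qquad\sT(0)=0 .
\]
Everything is holomorphic in $(c,j)$, and real for real arguments. The final point of the characteristic moves only in the direction $\p_T$. Hence the initial point satisfies
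\[
\frac{d\theta}{d\rho}=\sT'(\rho)\,\sG_{\e_0}^{-1}\p_T .
\]
This holds for small $\rho$, and for all $\rho$ by analytic continuation. By \eqref{eq:Lambda},
\begin{equation}\label{eq:string}
-c\,(\p_\rho y\,dx-\p_\rho x\,dy)=\sT'(\rho)\,\big(1+O(\e_0)\big)\frac{dz}z ,
\end{equation}
where the error is holomorphic and uniform on compact subsets of $\CC^*$.

We fix a small neighborhood of $T=0$, well inside the polydisc of convergence. A \emph{singular point} of a curve is a common zero of $dx$ and $dy$.

\begin{lemma}\label{lem:family}
There is $c_*=1/4+O(\e_0)$, real analytic in $j$, for which the following holds with $(p,\nu)$ as in \eqref{eq:main}. Let $\rho_c$ be the first positive zero of $\sT'$, and let $T_c=\sT(\rho_c)$.
\begin{enumerate}
\item The function $T_c-\sT$ has a zero of order $p$ at $\rho_c$. The curve at $\rho_c$ has $\nu$ singular points. They form one orbit of $z\mapsto\pm z^{\pm1}$ and are zeros of $dx$ of order $p-1$. The other zeros of $dx$ are simple.
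\item The inverse function $\rho(T)$ is holomorphic on a slit disc $\mathcal D=\{|T|<R_1\}\setminus[T_c,R_1)$ with $R_1>T_c$. The curve is regular for all $T\in\mathcal D$ outside the fixed neighborhood of $0$.
\item The function $T_c$ is analytic in $c\neq c_*$ and of class $C^2$. Its third derivative has a non-zero jump at $c_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\rho$ bounded away from $0$ we have $a_3=-\rho/3+O(\e_0)$, $a_5,a_7=O(\e_0)$ and $a_9=-10\e_0\gamma^8/c$. So $dx$ has six simple zeros of order of magnitude $\e_0^{1/6}$. Its other four zeros are the roots of a polynomial
\[
z^4-az^2+b,\qquad a=\frac1{c(1+\rho)}+O(\e_0),\qquad b=\rho+O(\e_0),
\]
with holomorphic coefficients. The zeros of $dy$ are the inverses of those of $dx$. The curve is therefore regular unless one of
\begin{equation}\label{eq:four}
1-b,\qquad a-1-b,\qquad a+1+b,\qquad a^2-4b
\end{equation}
vanishes. The first three detect singular points, and the last detects multiple zeros of $dx$. For $\e_0=0$ none of them vanishes when $|\rho|<\rho_c^0$. Indeed, in that case $|\rho|<1$, $c|1+\rho|^2<1$ and $4c^2|\rho||1+\rho|^2<c^2(1+\rho_c^0)^4\leq1$.

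Consider first $c_0=1/4$. Near $\rho=1$, the first two functions in \eqref{eq:four} have simple real zeros
\[
\rho_1=1+O(\e_0),\qquad\rho_2=c^{-1/2}-1+O(\e_0).
\]
The difference $\rho_1-\rho_2$ has a positive derivative in $c$, and we define $c_*$ as its zero. Evaluating \eqref{eq:string} at a singular point shows that $\sT'$ vanishes at $\rho_1$ and $\rho_2$. By \eqref{eq:T0} and Rouch\'e's theorem, $\sT'$ has exactly two zeros near $1$. Thus $\sT'$ is $(\rho-\rho_1)(\rho-\rho_2)$ times a non-vanishing holomorphic function. This holds first for $c\neq c_*$, and then for $c=c_*$ by continuity.

So $\rho_c=\min(\rho_1,\rho_2)$, and there are three cases at $\rho_c$.
\begin{itemize}
\item If $c<c_*$, then $b=1$ and $a>2$. All four roots are real, simple and singular.
\item If $c=c_*$, then $b=1$ and $a=2$. The points $\pm1$ are double roots and are singular.
\item If $c>c_*$, then $a=1+b$ and $0<b<1$. The roots are simple, and only $\pm1$ are singular.
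\end{itemize}
Also, $\sT(\rho_1)-\sT(\rho_2)$ is $(\rho_1-\rho_2)^3$ times a non-vanishing analytic function of $c$. This proves (1) and (3).

We note that all zeros of the functions \eqref{eq:four} near $\rho=1$ are real and not smaller than $\rho_c$. The third function has no zero there. The last has one simple zero, which must be real. It cannot lie to the left of $\rho_c$, because
\[
a^2-4b=(a-1-b)(a+1+b)+(1-b)^2 .
\]
For $c_0\neq1/4$ the argument is the same, except that only one of $\rho_1,\rho_2$ lies near $\rho_c^0$, and $a^2-4b$ does not vanish there.

To prove (2), take $T_c^0$ for $c=c_0$. Choose small discs $\mathbb D'\Subset\mathbb D$ centered at $T_c^0$, such that $\sT_0$ maps a neighborhood of $\rho_c^0$ properly onto $\mathbb D$. By \eqref{eq:inside}, for some $R_1>T_c^0$ the function $\rho_0$ is holomorphic near $\{|T|\leq R_1\}\setminus\mathbb D'$, and the functions \eqref{eq:four} do not vanish on its values. Both properties persist for $\rho(T)$ when $\e_0$ and $c-c_0$ are small.

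Over $\mathbb D$ the map $\sT$ remains proper, and its critical values are real. So $\rho(T)$ continues to both open halves of $\mathbb D$, where it is not real. It also continues along the real axis up to $T_c$, with values smaller than $\rho_c$. In either case it avoids the zeros of \eqref{eq:four}.
\end{proof}

\subsection{Local form of the curve}
Put $u=\rho_c-\rho$. The next lemma identifies the source of the universal constants.

\begin{lemma}\label{lem:normal}
Near each singular point there are a local coordinate $\zeta$, holomorphic in $u$, and a parameter $s$, with $s^2$ a local coordinate at $u=0$, such that for $\zeta=s\xi$
\begin{equation}\label{eq:normal}
\begin{aligned}
x&=x_*+x_\bullet\,s^p\big(\chi_p(\xi)+O(s)\big),\\
y-kx&=y_*+y_\bullet\,s^{p+1}\big(\chi_{p+1}(\xi)+O(s)\big).
\end{aligned}
\end{equation}
Here $x_*,y_*$ and $k,x_\bullet,y_\bullet\neq0$ are constants. The errors are holomorphic in $(s,\xi)$ for bounded $\xi$.
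\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:string} is unchanged by a $u$-dependent change of coordinate. So in any such coordinate
\[
\mathcal J=\p_uy\,\p_\zeta x-\p_ux\,\p_\zeta y
\]
is $u^{p-1}$ times a non-vanishing holomorphic function. Primes below denote derivatives in $u$.

Let $p=2$. Choose $\zeta$ with $x=x_0(u)+\zeta^2$, and write $y=\sum y_i(u)\zeta^i$. We have $y_1(0)=0$. Also $k=y_2(0)\neq0$, since the zero of $dy$ is simple by symmetry. At $\zeta=0$ we have $\mathcal J=-x_0'y_1$, so $x_0'(0)$ and $y_1'(0)$ are non-zero. At $u=0$, the coefficients of $\zeta$ and $\zeta^2$ in $\mathcal J$ give
\[
y_0'=kx_0',\qquad2y_1'=3x_0'y_3 .
\]
Define $s$ by $x_0(u)=x_0(0)-2s^2$. Then \eqref{eq:normal} holds with $x_\bullet=1$ and $y_\bullet=y_3(0)\neq0$.

Let $p=3$. By parity it is enough to consider $z=e^\zeta$. Since $y(z)=x(1/z)$, we can write
\[
\tfrac12(x-y)=X_1\zeta+X_3\zeta^3+\cdots,\qquad x+y=Y_0+Y_2\zeta^2+Y_4\zeta^4+\cdots,
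\]
with $X_1(0)=Y_2(0)=0$. The numbers $x_\bullet=X_3(0)$ and $y_\bullet=Y_4(0)$ are non-zero, because on the unperturbed critical curve $\p_\zeta x=4\gamma e^{-\zeta}\sinh^2\zeta$.

The constant term of $\mathcal J$ is $Y_0'X_1$. The coefficient of $\zeta^2$ gives
\begin{equation}\label{eq:z2}
3Y_0'X_3+Y_2'X_1-2X_1'Y_2=O(u^2).
\end{equation}
Hence $Y_0'(0)=0$. Since $Y_0'X_1$ has a zero of order exactly two, $X_1'(0)\neq0$. Define $s$ by $X_1=-3x_\bullet s^2$. At $u=0$ the coefficient of $\zeta^4$ in $\mathcal J$ gives $3Y_2'X_3=4X_1'Y_4$, so $Y_2=-4y_\bullet s^2+O(s^4)$. Finally \eqref{eq:z2} gives $Y_0=Y_0(0)+2y_\bullet s^4+O(s^6)$. This is \eqref{eq:normal} with $k=-1$.
\end{proof}

\section{Topological recursion at the critical point}\label{sec:critical}

Away from $T=0$ it is convenient to move the weight $T$ from the vertices to the faces. We substitute
\[
t_j\to T^{1-j/2}t_j,\quad\tilde t_j\to T^{1-j/2}\tilde t_j\quad(j\leq8),\qquad\hbar\to T^2\hbar,\qquad F_g\to T^{2-2g}F_g ,
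\]
and keep the same notation. The evolution equation keeps its form and its characteristics. Our model now has
\begin{equation}\label{eq:series}
F_g=\sum_nQ_{g,n}(1-c^2)^{-2n}T^n .
\end{equation}

At $\e=0$, by Euler's formula, $F_g$ is the free energy of a two-matrix model with vertex weight $1$. Every coordinate in $\theta$, including $T$ and $h$, now enters only through the coefficients of its potentials. Its curve is the previous one with $x$ and $y$ divided by $\sqrt T$. Since $T=T_c+O(s^{2p})$ and $2p\geq p+2$, this curve again has the form \eqref{eq:normal}. We put
\[
\Xi=-c\,x_\bullet y_\bullet\,s^{2p+1},\qquad\delta=|T_c-T|\asymp|s|^{2p},\qquad\alpha=\alpha_p .
\]

We may take the same $\Xi^2$ at all singular points. This is clear for $z\mapsto-z$. The involution $z\mapsto1/z$ matters only for $p=2$. It exchanges $x$ and $y$, and so transforms \eqref{eq:normal} into the same form with $(x_\bullet,y_\bullet)$ replaced by $(kx_\bullet,-y_\bullet/k)$. Thus, for a constant $\lambda\neq0$,
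\begin{equation}\label{eq:lambda}
\Xi^2\sim\lambda^{-1}(1-T/T_c)^\alpha .
\end{equation}

\subsection{Scaling of the recursion}

\begin{lemma}\label{lem:scaling}
Let $f_1,\dots,f_n$ be Laurent polynomials with coefficients holomorphic in $u$. For stable $(g,n)$,
\[
[f_1,\dots,f_n]_g=[\xi,\dots,\xi]_g^{(p)}\sum_{z_*}\Xi^{2-2g-n}\prod_{i=1}^n\big(s\,\p_\zeta f_i(z_*)\big)+o\big(\delta^{\alpha(1-g)-n}\big),
\]
where $z_*$ runs over the singular points. In particular the bracket is $O(\delta^{\alpha(1-g)-n})$.
\end{lemma}

\begin{proof}
Iterating \eqref{eq:TR} writes the bracket as a finite sum of iterated residues. They are indexed by connected trivalent graphs with $n$ legs and $2g-2+n$ vertices, each vertex being placed at a zero of $dx$. A vertex carries the inverse of $\om_{0,1}(z)-\om_{0,1}(\iota z)$. An edge carries $\om_{0,2}$ and a leg carries $df_i$, either of them possibly integrated from $\iota z$ to $z$.

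Near the singular points we use the coordinate $\xi$. The recursion is not affected by subtracting $kx+y_*$ from $y$, and the $(p,p+1)$ curve is regular. So all residues can be taken on contours independent of $s$.

A vertex near a singular point gives $\Xi^{-1}(1+O(s))$ times the vertex of the $(p,p+1)$ curve. A leg at such a vertex gives $(s\,\p_\zeta f_i(z_*)+O(s^2))d\xi$. An edge within one singular point tends to $d\xi\,d\xi'/(\xi-\xi')^2$, and an edge between different singular points is $O(s^2)$. All other factors are bounded.

The graphs placed entirely at one singular point give the main term. A vertex away from the singular points gains a factor $s^{2p+1}$, and loses at most $s^3$ through its legs. So all other graphs are smaller by at least a factor $s$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the stable tensors $F_g^{(n)}$ at $\e=0$ along the family of Lemma~\ref{lem:family}. They are holomorphic on $\mathcal D\setminus\{0\}$. Near $0$ this follows from convergence. Elsewhere it follows from Lemma~\ref{lem:jets} and analytic continuation, since the curve is regular and $\gamma a_9\neq0$. Components that vary only the potential of $B$ are covered by the symmetry $A\leftrightarrow B$. By Lemma~\ref{lem:scaling}, these tensors are $O(\delta^{\alpha(1-g)-n})$ as $T\to T_c$.

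Lemma~\ref{lem:transport} therefore applies. The third derivative of \eqref{eq:series} is holomorphic on $\mathcal D$, and
\[
\p_T^3F_g=F_g^{(3)}\big|_{\e=0}(v,v,v)+o\big(\delta^{\alpha(1-g)-3}\big),\qquad v=\sG_{\e_0}^{-1}\p_T .
\]

The vector $v$ is the derivative of our family with respect to $T$. So $\Lambda_v$ can be computed from \eqref{eq:Lambda} and \eqref{eq:normal}. A direct check gives
\[
(p+1)\chi_{p+1}\chi_p'-p\chi_p\chi_{p+1}'=-2p(p+1).
\]
Since $ds/dT\sim-s/(2p(T_c-T))$, we find
\[
s\,\p_\zeta\Lambda_v(z_*)\sim-2p(p+1)\,\frac\Xi s\,\frac{ds}{dT}\sim\frac{(p+1)\,\Xi}{T_c-T}.
\]

Split $v=v_A+v_B$ into variations of the two potentials. By symmetry, $F_g^{(3)}(v,v,v)=2F_g^{(3)}(v_A,v,v)$, and Lemmas~\ref{lem:jets} and~\ref{lem:scaling} apply to the right-hand side. The involution $z\mapsto1/z$ sends $\Lambda_{v_A}$ to $-\Lambda_{v_B}$. So the values of $d\Lambda_{v_A}/d\Lambda_v$ at the singular points add up to $\nu/2$. We obtain
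\begin{equation}\label{eq:third}
\p_T^3F_g=\Big(\nu(p+1)^3[\xi,\xi,\xi]_g^{(p)}+o(1)\Big)\frac{\Xi^{2-2g}}{(T_c-T)^3},
\end{equation}
uniformly as $T\to T_c$ in $\mathcal D$.

By the transfer theorem \cite[Section~VI.3]{FS}, a function holomorphic on $\mathcal D$ and equivalent to $(1-T/T_c)^{-\beta}$, $\beta>0$, has coefficients equivalent to $T_c^{-n}n^{\beta-1}/\Gamma(\beta)$. The corresponding statement for $O$-bounds holds for every real $\beta$. Together with \eqref{eq:lambda} and Lemma~\ref{lem:positive} below, this gives \eqref{eq:main} with $\mu=(1-c^2)^2/T_c$. The constant $\lambda$ is positive because $Q_{0,n}$ is.

The exponent in \eqref{eq:main} characterizes $c_*$, so $c_*$ does not depend on the choice of $\e_0$. For $J=0$ we may let $\e_0\to0$, and we get $c_*=1/4$. This proves (1), and (2) follows from Lemma~\ref{lem:family}(3).

For (3) we use $\mathbb E_nS^2=\p_h^2Q_{0,n}/Q_{0,n}$. Put $v'=\sG_{\e_0}^{-1}\p_h$. This vector is odd under $A\leftrightarrow B$. By Lemma~\ref{lem:jets} and the last statement of Lemma~\ref{lem:transport},
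\[
\p_T\p_h^2F_0=2[\Lambda_{v_A},\Lambda_{v'},\Lambda_{v'}]_0+O(1),\qquad
\p_T^3F_0=2[\Lambda_{v_A},\Lambda_v,\Lambda_v]_0+O(1).
\]
By \eqref{eq:03}, the contributions of a zero of $dx$ near a singular point to these two brackets differ by the factor $T^2\varphi^2$, where
\[
\varphi(z)=\frac{d\Lambda_{v'}}{T\,d\Lambda_v}=\frac{z^4-z^{-4}+2a(z^2-z^{-2})}{z^4+z^{-4}+2a(z^2+z^{-2})}+O(\e_0).
\]
Here we used that $(x^4)_+$ is proportional to $z^4+4a_1z^2$. The other zeros of $dx$ contribute $O(1)$. We have exactly $\varphi(-z)=\varphi(z)$ and $\varphi(1/z)=-\varphi(z)$, and the zero of $\varphi$ at $z=1$ is simple.

If $c<c_*$, let $z_*>1$ be the singular point with $z_*^2+z_*^{-2}=a$. Then $\p_T\p_h^2F_0\sim T_c^2\varphi(z_*)^2\p_T^3F_0$, which gives the claim with $\mathcal M(c)=\varphi(z_*)>0$. The value of $a-2$ at $\rho_1$ has a simple zero at $c=c_*$. So $z_*-1$ and $\mathcal M(c)$ are equivalent to positive multiples of $(c_*-c)^{1/2}$.

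If $c=c_*$, the relevant zeros of $dx$ are at $\zeta=\pm s+O(s^2)$. There $\varphi^2$ is equivalent to a common non-zero multiple of $s^2$. By \eqref{eq:third}, $\p_T\p_h^2F_0$ is then equivalent to a non-zero multiple of $(1-T/T_c)^{-1/3}$. Comparing its coefficients with $nQ_{0,n}\asymp\mu^nn^{-7/3}$ gives $\mathbb E_nS^2\sim C_1n^{5/3}$.

If $c>c_*$, the relevant zeros are at $\pm1+O(u)$. They contribute $O(1/u)$ to $\p_T^3F_0$, and $\varphi^2=O(u^2)$ at them. So $\p_T\p_h^2F_0$ is bounded, and hence holomorphic in $u$. Its coefficients are $O(T_c^{-n}n^{-3/2})$, which gives $\mathbb E_nS^2=O(n)$.
\end{proof}

\begin{remark}
For $J=0$ and $\e_0\to0$ we have $a=1/(2c)$ at $\rho=1$. Our formula then becomes $\mathcal M(c)=3\sqrt{1-16c^2}/(3-8c^2)$, which is the magnetization of \cite{BK}.
\end{remark}

\subsection{Positivity of the constants}

\begin{lemma}\label{lem:positive}
We have $[\xi,\xi,\xi]_g^{(p)}>0$ for $p=2,3$ and all $g\geq0$.
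\end{lemma}

\begin{proof}
Near each zero of $dx$ choose a coordinate $\zeta$ with $\iota\zeta=-\zeta$. The \emph{even part} of a differential consists of its terms $\zeta^{2k}d\zeta$, in each variable. The rest of a stable $\om_{g,n}$ is holomorphic and vanishes at $\zeta=0$. Hence only even parts, and the diagonal pole of $\om_{0,2}$, contribute to the residues in \eqref{eq:TR}. We shall choose the coordinates so that:
\begin{itemize}
\item[(a)] the even part of $\om_{0,1}$ is $-C\zeta^2(1-\sum_{k\geq1}e_k\zeta^{2k})d\zeta$, with $C,e_1>0$ and all $e_k\geq0$;
\item[(b)] the even parts of $\om_{0,2}$, with the diagonal pole removed, have non-negative coefficients;
\item[(c)] the even part of $d\xi$ has non-negative coefficients and a positive constant term.
\end{itemize}
In \eqref{eq:TR} the minus sign in (a) cancels the sign of $d(\iota\zeta)$. By induction, the even parts of all stable $\om_{g,n}$ have non-negative coefficients. All even powers of $\zeta$ occur in $(1-\sum e_k\zeta^{2k})^{-1}$. So the same induction shows that, at any one zero of $dx$, the coefficient of $\prod d\zeta_i/\zeta_i^2$ is positive. With (c) this proves the lemma.

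For $p=2$ take $\zeta=\xi$. For $p=3$ put, near $\xi=\pm1$,
\[
\xi=\pm2\cos(\pi/3\mp\psi),\qquad\psi=\tfrac23\arcsin\zeta .
\]
The even parts of $\om_{0,1}$ and $d\xi$ are $-8\sqrt3\,\zeta\sin4\psi\,d\zeta$ and $\sqrt3\,d\sin\psi$. Properties (a) and (c) follow from the expansion
\[
\sin(\beta\arcsin\zeta)=\beta\sum_{k\geq0}\frac{\zeta^{2k+1}}{(2k+1)!}\prod_{i=1}^k\big((2i-1)^2-\beta^2\big)
\]
with $\beta=8/3$ and $\beta=2/3$.

For (b), write $\om_{0,2}=dd'\log(\xi-\xi')$. Subtract $\log(\zeta-\zeta')$ if both variables are near the same zero of $dx$. By the addition formulas, the part of the resulting function that is odd in both variables is
\[
\tfrac14G\big(\tfrac{\psi+\psi'}2\big)-\tfrac14G\big(\tfrac{\psi-\psi'}2\big).
\]
Here, for equal and for different zeros respectively,
\[
G(\tau)=\log\frac{\sin^3(3\tau/2)}{\sin^3\tau\,\cos(3\tau/2)},\qquad G(\tau)=\log\frac{\cos^3\tau}{\cos3\tau}.
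\]
Write $-\log(\sin\tau/\tau)=\sum_{k\geq1}b_k\tau^{2k}$, with $b_k>0$. Then $-\log\cos\tau=\sum(4^k-1)b_k\tau^{2k}$. For $k\geq1$ the coefficients of $\tau^{2k}$ in the two functions $G$ are
\[
\big((9/4)^k(4^k-4)+3\big)b_k\qquad\text{and}\qquad(4^k-1)(9^k-3)b_k .
\]
They are positive, and $\psi(\zeta)$ has non-negative coefficients. This gives (b).
\end{proof}

\section{Maps with many colors at high temperature}\label{sec:high}

The value $c=1$ was excluded above. In this case the spins play no special role, and \eqref{eq:Q} describes an arbitrary weakly interacting coloring. It includes every symmetric incidence matrix with entries close to $1$, and uncolored quadrangulations weighted by their patterns. The following statement is an all-genus counterpart of the planar result of \cite{Ma}.

\begin{theorem}
Let $c=1$. For every sufficiently small interaction $J$, even or not, there are $\mu,\lambda>0$ such that for all $g\geq0$
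\[
Q_{g,n}\sim2\,\kappa_g^{(2)}\,\lambda^{g-1}\,\mu^n\,n^{5(g-1)/2-1}.
\]
\end{theorem}

\begin{proof}
Absorb the spins into the labels, which changes $\mu$ by a factor $2$. Take
\[
U=A^2-\tfrac14A^4+\tfrac12B^2-AB .
\]
The propagator of $A$ is $1$. So the proof of Lemma~\ref{lem:cells} applies with edge weight $1$ and the letter $A$ on all free sides.

Here $dd'=3$, and $H$ depends only on $m_1,m_2$. We set $\tilde t=0$, add no terms of degree ten, and average $H$ only over $(A,B)\mapsto(-A,-B)$. With $t_1=0$ and $\rho=\gamma^2$, the solution of \eqref{eq:curve} is
\begin{gather*}
x=\gamma(z+z^{-1}),\qquad y=\gamma\big(z^{-1}+(2-2t_2-3\rho)z-\rho z^3\big),\\
T=(1-2t_2)\rho-3\rho^2 .
\end{gather*}
The zeros of $dx$ are $\pm1$, and they are simple. They are singular exactly when $1-2t_2-6\rho=0$, and then they are simple zeros of $dy$.

The proofs of Lemmas~\ref{lem:family} and~\ref{lem:normal} now apply with $\sT_0=\rho-3\rho^2$, with this single function in place of \eqref{eq:four}, and with $p=\nu=2$. After the substitution of Section~\ref{sec:critical}, all of $t_1,t_2,T$ change only the potential of $A$. So Lemma~\ref{lem:jets} applies to $F_g^{(3)}(v,v,v)$ directly. Lemmas~\ref{lem:scaling} and~\ref{lem:transport} give \eqref{eq:third}, and we conclude as before.
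\end{proof}

\begin{remark}
Weakness of the interaction is used throughout, to keep the flow \eqref{eq:flow} close to the identity. Our results do not cover rules that are far from every two-matrix model, such as the 6-colored maps of \cite{DOPS} with general weights.
\end{remark}

\end{document}
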